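\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Mixing for NLS with localized damping and noise]{Mixing for nonlinear Schr\"odinger equations in dimensions up to three with localized damping and localized degenerate noise}
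\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation on the torus of dimension $d\le3$, with any energy-subcritical odd power. The damping and the noise may both be confined to an arbitrarily thin region, and $d+1$ complex noise modes suffice. We prove that there is a unique invariant measure, that it is carried by smooth functions, and that it attracts the law of every finite-energy solution in $H^1$. The rate is exponential for bounded Haar noise and stretched exponential for white noise. The proof uses no nonlinear smoothing. It rests on a Morawetz multiplier, which makes the linearized flow a contraction up to a compact error of polynomial size, and on unique continuation from a single slab.
\end{abstract}

\maketitle

\section{Introduction}

Does a nonlinear wave that is stirred in a few directions, and absorbed in a small part of space, forget its initial state? For parabolic equations, questions of this kind are answered by combining the smoothing effect with hypoellipticity or control theory. The nonlinear Schr\"odinger (NLS) equation has no smoothing effect. When the damping is localized, it has no evident dissipation at high frequencies either.

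Two recent results frame the problem. Chen, Xiang and Zhang \cite{CXZ} proved exponential mixing with localized damping and noise on two Fourier modes. Their equation is one-dimensional and their noise is bounded. Liu, Lu and Shi \cite{LLS} treated the cubic equation on $\T^3$ with degenerate white noise. Their damping is constant, their noise must saturate the whole torus, and their rate is polynomial.

In this paper we allow dimensions two and three, white noise, localized damping and localized finite-dimensional noise at the same time.

\subsection{Main result}

Let $\T^d=(\R/2\pi\mathbb Z)^d$ with $d\in\{1,2,3\}$. Let $p\ge3$ be an odd integer, with $p=3$ if $d=3$. We consider
\begin{equation}\label{NLS}
iu_t+\Delta u+ia(x)u=|u|^{p-1}u+i\sum_{j=1}^m\eta_j(t)g_j(x),\qquad u(0)=u_0\in H^1(\T^d).
\end{equation}
Write $\cN(u)=|u|^{p-1}u$. Its real differential is
\[
D\cN(u)v=\tfrac{p+1}2|u|^{p-1}v+\tfrac{p-1}2|u|^{p-3}u^2\bar v.
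\]
We make three assumptions.

\begin{itemize}
\item[$(\mathbf{S1})$] (Localized damping) The function $a\ge0$ is smooth. There is a smooth real vector field $X$ on $\T^d$ with $DX=\Id$ in a neighborhood of $\{a=0\}$.

\item[$(\mathbf{S2})$] (Locally saturating profiles) The functions $g_j\in C^\infty(\T^d;\mathbb C)$ are linearly independent over $\R$. Put $\cH=\cH_0=\operatorname{span}_\R\{g_j\}$ and
\[
\cH_{n+1}=\cH_n+\operatorname{span}_\R\{iD\cN(h)e:\ h\in\cH,\ e\in\cH_n\}.
\]
For some nonempty open interval $I$, the $L^2$-closure of $\bigcup_n\cH_n$ contains every $L^2$ function supported in the slab $\{x_1\in I\}$.

\item[$(\mathbf{S3})$] (White or Haar noise) The $\eta_j$ are independent real processes. Either they are all standard white noises, or they are all copies of the Haar noise
\[
\sum_{k\ge0}\zeta_k\mathbf 1_{[k,k+1)}(t)+\sum_{n\ge1}\sum_{l\ge0}c_n\zeta_{nl}h_{nl}(t).
\]
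Here $h_{nl}$ equals $1$ on the first half of $[l2^{-n},(l+1)2^{-n})$, equals $-1$ on the second half, and vanishes elsewhere. The weights are $c_n=c_*n^{-s_*}$ with $c_*>0$ and $s_*>1$. The $\zeta$'s are i.i.d., with a Lipschitz density that is supported in $[-1,1]$ and positive at $0$.
\end{itemize}

Assumption $(\mathbf{S1})$ holds as soon as $a>0$ on the $d$ hyperplanes $\{x_j=0\}$: take $X=x$ in the cube $(0,2\pi)^d$ and cut it off near the faces. For $d=1$ it holds for every smooth $a\ge0$ that is not identically zero. Assumption $(\mathbf{S2})$ holds for
\begin{equation}\label{example}
\cH=\operatorname{span}_{\mathbb C}\{\chi,\ \chi e^{ix_1},\dots,\chi e^{ix_d}\},
\end{equation}
where $\chi$ is any smooth function with no zero on the single hyperplane $\{x_1=0\}$ (Lemma~\ref{lem:example}). Thus the supports of $a$ and of the noise can have arbitrarily small volume. The choice $\chi=1$ gives noise on $d+1$ Fourier modes.

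Time ranges over $[0,\infty)$ for white noise and over the nonnegative integers for Haar noise. In both cases $u(t)$ is a Markov process in $H^1$.

\begin{maintheorem}
Assume $(\mathbf{S1})$--$(\mathbf{S3})$. Then the solutions of \eqref{NLS} are almost surely global, and the process $u(t)$ has a unique invariant measure $\mu\in\mathcal P(H^1)$. It satisfies $\mu(C^\infty)=1$. There are $C,\gamma>0$ and $\beta\in(0,1]$ such that
\begin{equation}\label{main}
\|\mathscr D(u(t))-\mu\|_{L(H^1)}^*\le C(1+E(u_0))\,e^{-\gamma t^\beta}\qquad\text{for all }u_0\in H^1\text{ and all }t.
\end{equation}
For Haar noise one can take $\beta=1$. For white noise, $\beta$ depends only on $d$ and $p$.
\end{maintheorem}

The energy $E$ and the dual-Lipschitz distance are defined in Section~\ref{sec:notation}.

\begin{remark}
For Haar noise, $d=1$ and $\chi=1$, this is the setting of the main theorem of \cite{CXZ}. For $d=2,3$ it is, to our knowledge, the first exponential mixing theorem for NLS with weak damping. For white noise we know of no earlier ergodicity result for NLS with localized damping, even when $d=1$.

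The theorem also improves on \cite{LLS} in the setting of that paper. Constant damping satisfies $(\mathbf{S1})$, and their saturation condition implies $(\mathbf{S2})$. Their polynomial rate becomes stretched exponential, and their regularity $H^{2-}$ of $\mu$ becomes $C^\infty$.
\end{remark}

\begin{remark}
Two questions are not settled here. We do not obtain $\beta=1$ for white noise, a problem raised in \cite{KdV}. Also, for $d\ge2$ we do not treat damping on an arbitrary open set.
\end{remark}

\subsection{Strategy and ingredients}

We follow the scheme of \cite{CXZ}. If the linearized flow is a contraction up to a compact operator, and if the noise can approximately cancel that operator, then nearby trajectories can be coupled. As in \cite{LLS}, we measure distances in $L^2$, where energy balls are compact.

\subsubsection{A criterion with a stretched exponential rate}
For white noise we only know that the logarithm of the Lipschitz constant of the flow is bounded by a power of the energy. This bound has no exponential moment. Theorem~\ref{thm:criterion} shows that it still yields the rate $e^{-\gamma n^\beta}$. The same proof gives $\beta=1$ for bounded noise.

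\subsubsection{Asymptotic compactness without nonlinear smoothing}
In \cite{CXZ}, compactness comes from nonlinear smoothing, which depends on the structure of one-dimensional resonances. In \cite{LLS}, the contraction comes from the factor $e^{-at}$, which requires $a$ to be constant. We use instead the Morawetz functional $G(u)=\im\int\bar u\,X\cdot\nabla u$, in two ways.

Added to the energy, it gives a strict Lyapunov function. Evaluated at $(1-\Delta)^{-1/2}v$, it shows that the high frequencies of a linearized solution $v$ decay at a rate \emph{independent of the reference trajectory} (Proposition~\ref{prop:key}). The error in this estimate is polynomial in the size of the trajectory. It can therefore be averaged over Gaussian noise and iterated, which gives the smoothness of $\mu$ and the convergence in $H^1$.

\subsubsection{Control from a slab}
The roughness of the noise forces any obstruction to controllability to be orthogonal to every $\cH_n$. This only shows that an adjoint solution vanishes in a slab. That solution is merely in $L^2$, and its potential is merely in $L^1_tL^\infty_x$. Lemma~\ref{lem:ucp} proves unique continuation at this regularity over a long time interval, which is all that the criterion needs.

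\subsection{Related literature}

\subsubsection{Parabolic equations}
Mixing with degenerate noise goes back to Hairer and Mattingly \cite{HM06} for white noise, and to Kuksin, Nersesyan and Shirikyan \cite{KNS} for Haar noise. Spatially localized noise was introduced by Shirikyan \cite{Shi}. Nersesyan \cite{Ner} treated noise that is both localized and finite-dimensional, and \cite{LXZ} treats localized white noise for the Allen--Cahn equation. We take the transformation of the noise and the observability of Haar series from \cite{KNS}. The use of Brownian roughness to generate brackets goes back to Mattingly and Pardoux \cite{MP}.

\subsubsection{Dispersive and hyperbolic equations}
Debussche and Odasso \cite{DO} proved polynomial mixing for the one-dimensional NLS with white noise on many modes. See \cite{NP} for the line and \cite{BFZ} for large damping. Asymptotic compactness was brought into the subject in \cite{LWXZZ,CXZZ}, and its linearized form in \cite{CXZ}.

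The closest methods are those of Liu and Lu \cite{LL} and Liu, Lu and Shi \cite{LLS}. They couple in a weak metric and cancel a compact defect by finitely many directions of the noise. Our Lemma~\ref{lem:control} is a version of their construction. That the term $u^2\bar v$ is compact, and that brackets can be computed at the energy regularity, is also shown in \cite{LLS} by other arguments.

Uniform decay for the unforced cubic equation with damping near the faces of the cube is due to Le Balc'h and Martin \cite{LM}, who combine Carleman estimates with Morawetz multipliers. Deterministic asymptotic smoothing on $\T^2$ is due to Goubet \cite{Gou}.

\subsection{Organization}
Section~\ref{sec:rds} proves the abstract criterion. Section~\ref{sec:dyn} deals with dissipation and asymptotic compactness, and Section~\ref{sec:control} with controllability. The Main Theorem is proved in Section~\ref{sec:apply}. Two elementary probabilistic lemmas are proved in the Appendix.

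\subsection{Notation and convention}\label{sec:notation}

\noindent$\bullet$ \emph{Function spaces.} Hilbert spaces are regarded as real. On $L^2(\T^d)$ we write $\langle f,g\rangle=\re\int f\bar g$ and denote the norm by $\|\cdot\|$. The energy is
\[
E(u)=\tfrac12\|u\|^2+\tfrac12\|\nabla u\|^2+\tfrac1{p+1}\int|u|^{p+1}.
\]
Note that $H^1\subset L^{2p}$. Mixed norms such as $L^1L^\infty$ are taken first in space and then in time.

\noindent$\bullet$ \emph{Fourier analysis.} The letters $N,L$ denote powers of two. The operator $\Pi_{\le N}$ is a standard smooth, real, even Fourier cutoff, equal to $1$ for $|k|\le N$ and to $0$ for $|k|\ge2N$. We put $\Pi_1=\Pi_{\le1}$, $\Pi_N=\Pi_{\le N}-\Pi_{\le N/2}$ for $N\ge2$, and
\[
|u|_s=\sup_NN^s\|\Pi_Nu\|.
\]

\noindent$\bullet$ \emph{Measures.} The law of a random variable is $\mathscr D(\cdot)$. For a metric space $Y$, we let $\|\mu-\nu\|^*_{L(Y)}$ be the supremum of $|\int f\,d(\mu-\nu)|$ over all $f\colon Y\to\R$ with $\sup|f|+\Lip f\le1$.

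\noindent$\bullet$ \emph{Constants.} The constants $C,c$ may change from line to line. From Section~\ref{sec:dyn} on, so may the exponents $K\ge1$ and $\theta>0$, which depend only on $d$ and $p$.

\section{Mixing of random dynamical systems}\label{sec:rds}

\subsection{General criterion}

Let $(H,\|\cdot\|)$ be a separable Hilbert space and let $\cX\subset H$. Let $\rho\colon\cX\to[1,\infty)$ be a function whose sublevel sets $\cX_R=\{\rho\le R\}$ are compact in $H$. Let $\ell$ be a probability measure on a separable Banach space $Z$, and let $Z_0$ be the span of a linearly independent sequence $(\psi_k)$ in $Z$.

Let $S\colon\cX\times Z\to H$ be a Borel map such that, for each $u$, we have $S(u,z)\in\cX$ for $\ell$-a.e.\ $z$. Consider the Markov chain
\[
u_n=S(u_{n-1},z_n),
\]
where the $z_n$ are independent with law $\ell$. Its semigroup is denoted by $P_n$. We assume the following.

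\begin{itemize}
\item[$(\mathbf{H1})$] \textbf{Lyapunov structure.} There are $q\in(0,1)$, $C_0,K\ge1$ and a Borel function $\xi\colon\cX\times Z\to[1,\infty)$ with $\sup_u\int e^{\xi(u,z)}\ell(dz)<\infty$. With $B(u,z)=C_0(\rho(u)+\xi(u,z))^K$, for all $u,u'$ and $\ell$-a.e.\ $z$,
\[
\rho(S(u,z))\le q\rho(u)+\xi(u,z),\qquad \|S(u',z)-S(u,z)\|\le e^{B(u,z)+B(u',z)}\|u'-u\|.
\]

\item[$(\mathbf{H2})$] \textbf{Asymptotic compactness of linearization.} There is $q_0\in(0,1)$ with the following property. For each $u_*\in\cX$ and $\ell$-a.e.\ $z_*$ there are a bounded operator $J$ on $H$ and a linear map $A\colon Z_0\to H$ such that
\begin{equation}\label{diff}
S(u',z+h)-S(u,z)=J(u'-u)+Ah+o(\|u'-u\|+\|h\|_Z)
\end{equation}
as $u,u'\to u_*$ in any fixed $\cX_R$, $z\to z_*$ in $Z$, and $h\to0$ in any fixed finite-dimensional subspace of $Z_0$. Moreover, $\limsup\|Jv_n\|\le q_0$ for every weakly null sequence of unit vectors $v_n$.

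\item[$(\mathbf{H3})$] \textbf{Dissipativity.} There is $R_0$ such that for all $R,\delta>0$ one can find $n_0\ge1$ and $\pi_0>0$ with the following property. Two trajectories issued from $\cX_R$ and driven by the same noise satisfy
\[
\PP\big(u_{n_0},u'_{n_0}\in\cX_{R_0},\ \|u_{n_0}-u'_{n_0}\|\le\delta\big)\ge\pi_0.
\]

\item[$(\mathbf{H4})$] \textbf{Approximate controllability.} For each $u_*$ and $\ell$-a.e.\ $z_*$, the space $A(Z_0)$ is dense in $H$.

\item[$(\mathbf{H5})$] \textbf{Decomposability.} The measure $\ell$ is the law of an almost surely convergent series $\sum_k\zeta_k\psi_k$. The $\zeta_k$ are independent real random variables with densities in $W^{1,1}(\R)$.
\end{itemize}

\begin{theorem}\label{thm:criterion}
Assume $(\mathbf{H1})$--$(\mathbf{H5})$. Put $\beta=1$ if $\xi$ is bounded, and $\beta=1/(4K+1)$ otherwise. Then the chain has a unique invariant probability measure $\mu$ on $\cX$, and there are $C,\gamma>0$ such that
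\[
\|P_n^*\delta_u-\mu\|^*_{L(H)}\le C\rho(u)e^{-\gamma n^\beta}\qquad\text{for all }u\in\cX,\ n\ge0.
\]
\end{theorem}

\subsection{Overview of proof}
We first shift the noise of one trajectory so that the distance to another contracts by a fixed factor. This works at bounded energy and outside a set of noises of small probability. On the remaining steps the distance may grow. These steps are rare, and the Cauchy--Schwarz inequality bounds their total effect by a sum that concentrates at a stretched exponential rate. If the coupling breaks down, we start it again.

\subsection{Control property}
Fix $q_1\in(q_0,1)$.

\begin{lemma}\label{lem:control}
Let $R\ge1$ and $\varepsilon\in(0,1)$. There are $\delta_1,C_1>0$ and a finite-dimensional space $F\subset Z_0$ with the following property. To each pair $u,u'\in\cX_R$ with $r=\|u-u'\|\le\delta_1$ one can attach, in a Borel way, a map $\Phi\colon Z\to F$ and a set $\Gamma\subset Z$ such that
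\[
\ell(\Gamma)\ge1-\varepsilon,\qquad \sup\|\Phi\|_Z+\Lip\Phi\le C_1r,
\]
and
\begin{equation}\label{control}
\|S(u',z+\Phi(z))-S(u,z)\|\le
\begin{cases}q_1r&\text{for }z\in\Gamma,\\ r+\|S(u',z)-S(u,z)\|&\text{for all }z.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Choose $q_2\in(q_0,q_1)$ and put $\omega=(q_1-q_2)/2$. Fix $u_*\in\cX_R$ and a point $z_*$ at which $(\mathbf{H2})$ and $(\mathbf{H4})$ hold. There is an orthogonal projection $\Pi$ of finite rank with $\|J(\Id-\Pi)\|<q_2$. Since $A(Z_0)$ is dense, we can approximate $J\Pi$ by $AD$, where $D\colon H\to Z_0$ is a bounded operator of finite rank. So we can arrange that $\|J-AD\|\le q_2$.

By \eqref{diff} there is $r_*>0$ such that, with $v=u'-u$,
\begin{equation}\label{local}
\|S(u',z-\chi Dv)-S(u,z)-(1-\chi)Jv-\chi(J-AD)v\|\le\omega\|v\|
\end{equation}
whenever $u,u'\in\cX_R$ are within $r_*$ of $u_*$, $z$ is within $r_*$ of $z_*$, and $\chi\in[0,1]$. For $\chi=1$, this bounds $\|S(u',z-\chi Dv)-S(u,z)\|$ by $q_1\|v\|$. For $\chi=0$, it gives $\|Jv\|\le\|S(u',z)-S(u,z)\|+\omega\|v\|$. Hence for every $\chi$,
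\[
\|S(u',z-\chi Dv)-S(u,z)\|\le\|S(u',z)-S(u,z)\|+(q_2+2\omega)\|v\|.
\]

Keep $u_*$ fixed and let $z_*$ vary. The open balls of center $z_*$ and radius $r_*$ cover a set of full measure. As $Z$ is separable, finitely many of them cover a set of measure greater than $1-\varepsilon$. Let $D_i$ be the corresponding operators, and let $r(u_*)$ be the smallest of their radii.

By inner regularity there are disjoint compact sets $\Gamma_i$, one in each ball, whose union $\Gamma$ has measure at least $1-\varepsilon$. Choose Lipschitz functions $\chi_i\colon Z\to[0,1]$ with disjoint supports contained in the respective balls, and with $\chi_i=1$ on $\Gamma_i$. Then
\[
\Phi(z)=-\sum_i\chi_i(z)D_i(u'-u)
\]
satisfies \eqref{control} whenever $u$ and $u'$ are within $r(u_*)$ of $u_*$.

Finally, cover $\cX_R$ by finitely many balls of center $u_*$ and radius $r(u_*)/2$, and let $\delta_1$ be smaller than all their radii. Given $u$, use the first ball that contains it.
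\end{proof}

\subsection{Mixing via control and coupling}

Given $R$ and $\varepsilon$, we define a coupled chain $(u_k,u'_k)$ driven by $(z_k,z'_k)$. Write
\[
r_k=\|u_k-u'_k\|,\qquad V_k=\rho(u_k)+\rho(u'_k).
\]

Suppose first that $u_{k-1},u'_{k-1}\in\cX_R$ and $r_{k-1}\le\delta_1$. Take $\Phi$ and $\Gamma$ from Lemma~\ref{lem:control}. After decreasing $\delta_1$, Lemma~\ref{lem:TV} shows that $\Id+\Phi$ is a homeomorphism of $Z$, and that $(\Id+\Phi)_*\ell$ is within $Cr_{k-1}$ of $\ell$ in total variation. Let $(\hat z,z'_k)$ be a maximal coupling of these two measures. It can be chosen to depend measurably on $(u_{k-1},u'_{k-1})$ \cite[Theorem 1.2.28]{KS}. Put $z_k=(\Id+\Phi)^{-1}\hat z$. We say that step $k$ \emph{fails} if $z'_k\ne z_k+\Phi(z_k)$, and that it is \emph{exceptional} if $z_k\notin\Gamma$.

In all other cases we take $z'_k=z_k$, and the step neither fails nor is exceptional.

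Conditionally on the past $\mathcal F_{k-1}$, both $z_k$ and $z'_k$ have law $\ell$. The step fails with conditional probability at most $Cr_{k-1}$, and is exceptional with conditional probability at most $\varepsilon$.

Put $\lambda=-\log q_1$. For $\delta\in(0,\delta_1^2)$ with $\delta<1$, let $\sigma$ be the first $k\ge1$ such that step $k$ fails or $r_k>\delta^{1/2}e^{-\lambda k/2}$.

\begin{lemma}\label{lem:coupling}
There are $R,\varepsilon,\delta,\gamma_0>0$ such that, if $u_0,u'_0\in\cX_{R_0}$ and $r_0\le\delta$, then
\[
\E\big[(1+V_\sigma)e^{\gamma_0\sigma^\beta};\ \sigma<\infty\big]\le\tfrac12.
\]
\end{lemma}

\begin{proof}
Put
\begin{align*}
\Xi_j&=\xi(u_{j-1},z_j)+\xi(u'_{j-1},z_j)+\xi(u'_{j-1},z'_j),\\
\Lambda_j&=\lambda+\log2+B(u_{j-1},z_j)+B(u'_{j-1},z_j).
\end{align*}
By $(\mathbf{H1})$ and H\"older's inequality,
\[
\E(e^{\Xi_j/3}\mid\mathcal F_{j-1})\le C,\qquad V_j\le qV_{j-1}+\Xi_j,\qquad\Lambda_j\le C(V_{j-1}+\Xi_j)^K.
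\]
Fix $k\ge1$, and set $s=\frac12\log(1/\delta)$ and $n=k+s$.

\emph{Step 1.} We claim that, outside an event of probability at most $Ce^{-cn^\beta}$,
\begin{equation}\label{conc}
\sum_{j\le k}(\Lambda_j^2+V_{j-1})\le C_2n,
\end{equation}
with constants independent of $R,\varepsilon,\delta$.

By convexity, $V_j^{2K}\le qV_{j-1}^{2K}+C\Xi_j^{2K}$. It therefore suffices to bound $\sum_{j\le k}\Xi_j^{2K}$ by $Cn$. This is trivial if $\xi$ is bounded. Otherwise, the probability that $\Xi_j>n^\beta$ for some $j\le k$ is at most $Cne^{-n^\beta/3}$. The variables $\min(\Xi_j,n^\beta)^{2K}$ are bounded by $n^{2K\beta}$ and have bounded conditional means. By Azuma's inequality, their sum exceeds $Cn$ with probability at most $\exp(-cn^{1-4K\beta})=e^{-cn^\beta}$.

\emph{Step 2.} Azuma's inequality also shows that, outside an event of probability at most $e^{-\varepsilon^2n/2}$, at most $2\varepsilon n$ of the first $k$ steps are exceptional. Call step $j$ \emph{bad} if it is exceptional or if $V_{j-1}>R$. Outside the two events just described, at most $(2\varepsilon+C_2/R)n$ steps are bad. By the Cauchy--Schwarz inequality,
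\[
\sum_{j\le k,\ j\text{ bad}}\Lambda_j\le C_2^{1/2}(2\varepsilon+C_2/R)^{1/2}n.
\]
We now fix $R$ and $\varepsilon$ so that the right side is less than $\min(1,\lambda/2)\,n$.

\emph{Step 3.} Suppose that $\sigma=k$ and that step $k$ does not fail. Then $r_{j-1}\le\delta_1$ for all $j\le k$. By \eqref{control} and $(\mathbf{H1})$, we have $r_j\le e^{-\lambda+\Lambda_j}r_{j-1}$ at the bad steps and $r_j\le e^{-\lambda}r_{j-1}$ at the others. Since $r_k>r_0e^{s-\lambda k/2}$, the sum of $\Lambda_j$ over the bad steps exceeds $s+\lambda k/2$. So one of the two events of Steps 1 and 2 occurs.

The probability that $\sigma\ge k$ and step $k$ fails is at most $Ce^{-s-\lambda(k-1)/2}$. Altogether,
\[
\PP(\sigma=k)\le Ce^{-c(k+s)^\beta},
\]
with constants independent of $\delta$. Since $\E V_k^2\le C$, the expectation in the lemma is at most
\[
C\sum_ke^{\gamma_0k^\beta-c(k+s)^\beta/2}.
\]
For $\gamma_0=c/4$ this tends to zero as $\delta\to0$.
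\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We use a weight as in the proof of Harris' theorem in \cite{HM11}. Choose $C_3\ge1$ such that $\E V_n\le qV_0+C_3$ for $n\ge1$. Put $R_1=2C_3/(1-q)$. Take $n_0$ and $\pi_0$ from $(\mathbf{H3})$, applied to $R_1$ and to the $\delta$ of Lemma~\ref{lem:coupling}. Set $\nu=\pi_0/(4C_3)$ and $U_k=1+\nu V_k$.

Start from any pair $(u,u')$ and run $n_0$ steps with the same noise. Let $\Omega_0$ be the event in $(\mathbf{H3})$. Outside $\Omega_0$, put $\tau=n_0$. On $\Omega_0$, continue with the coupled chain and put $\tau=n_0+\sigma$. For $\gamma\le\gamma_0$, Lemma~\ref{lem:coupling} and the subadditivity of $t\mapsto t^\beta$ give
\[
\E[U_\tau e^{\gamma\tau^\beta};\tau<\infty]\le e^{\gamma n_0^\beta}\big(\E U_{n_0}-\tfrac12\PP(\Omega_0)\big).
\]
The bracket is at most $1-\pi_0/4+\nu qV_0$ if $V_0\le R_1$, and at most $1+\nu\frac{1+q}2V_0$ if $V_0>R_1$. In both cases it is at most $U_0$ times a fixed number less than $1$. So for small $\gamma\le\lambda/2$ there is $\vartheta<1$ with
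\begin{equation}\label{harris}
\E[U_\tau e^{\gamma\tau^\beta};\tau<\infty]\le\vartheta U_0.
\end{equation}

Let $\sup|f|+\Lip f\le1$ and put $D_n(u,u')=|P_nf(u)-P_nf(u')|$. On $\{\tau>n\}$ we have $r_n\le e^{-\lambda(n-n_0)/2}$, provided $n\ge n_0$. The strong Markov property therefore gives
\[
D_n(u,u')\le Ce^{-\lambda n/2}+\E[D_{n-\tau}(u_\tau,u'_\tau);\tau\le n].
\]
We have $\tau\ge1$ and $e^{-\gamma(n-\tau)^\beta}\le e^{-\gamma n^\beta}e^{\gamma\tau^\beta}$. By \eqref{harris} and induction on $n$,
\begin{equation}\label{twopoint}
D_n(u,u')\le\frac{C}{1-\vartheta}\big(1+\nu\rho(u)+\nu\rho(u')\big)e^{-\gamma n^\beta}.
\end{equation}

Integrate \eqref{twopoint} in $u'$ against $P_k^*\delta_u$, and use $\E\rho(u_k)\le\rho(u)+C$. This shows that $P_n^*\delta_u$ is a Cauchy sequence, and that it converges at the stated rate to a probability measure $\mu$ on $H$. By \eqref{twopoint}, $\mu$ does not depend on $u$.

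The measures $P_n^*\delta_u$, and hence $\mu$, give mass $1-O(1/R)$ to the compact set $\cX_R$. By $(\mathbf{H1})$, the bounded function $P_1f$ is continuous on each $\cX_R$. We may therefore pass to the limit in $\int P_1f\,dP_n^*\delta_u=\int f\,dP_{n+1}^*\delta_u$, so $\mu$ is invariant. Uniqueness follows from the convergence for every $u$.
\end{proof}

\section{Global dynamics of Schr\"odinger equations}\label{sec:dyn}

Fix $T>0$. Let $Z$ be the space of continuous paths $z\colon[0,T]\to\cH$ with $z(0)=0$, with the supremum norm. For $z(t)=\sum_jg_j\int_0^t\eta_j$, equation \eqref{NLS} reads
\begin{equation}\label{duhamel}
u(t)=e^{it\Delta}u_0+z(t)+\int_0^te^{i(t-s)\Delta}\big(i\Delta z-au-i\cN(u)\big)\,ds.
\end{equation}
This makes sense for every $z\in Z$.

We use the Strichartz estimate of Bourgain and Demeter \cite[Theorem 2.4]{BD}: for $r\ge2(d+2)/d$ and $\varepsilon>0$,
\[
\|e^{it\Delta}\Pi_Nf\|_{L^r([0,T]\times\T^d)}\le C_\varepsilon N^{\frac d2-\frac{d+2}r+\varepsilon}\|f\|.
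\]
Take $r=10/3$ if $d=3$, and $r=p+3$ if $d\le2$. Then $r>p-1$ and $\frac d2-\frac2r<1$. By Bernstein's inequality there is $\alpha\in(0,1)$ such that
\begin{equation}\label{strichartz}
\|e^{it\Delta}f\|_{L^r(0,T;C^\alpha)}\le C\|f\|_{H^1}.
\end{equation}
A \emph{solution} is a function $u\in C([0,T];H^1)\cap L^r(0,T;C^\alpha)$ that satisfies \eqref{duhamel}. We put
\[
\|u\|_\cS=\|u\|_{L^\infty H^1}+\|u\|_{L^rC^\alpha},
\]
and we call $b=2+\|u\|_\cS+\|z\|_{C^{1/3}}$ the \emph{size} of the solution.

The linearized equation is
\begin{equation}\label{lin}
v_t=i\Delta v-av-iD\cN(u)v+F,\qquad F\in L^1L^2.
\end{equation}
Its potential lies in $L^1L^\infty$, so it is well posed in $L^2$, forward and backward in time. The central estimate of the paper is the following.

\begin{proposition}\label{prop:key}
There is $\kappa>0$, depending only on $a$ and $X$, with the following property. Let $u$ be a solution of size $b$, and let $v\in C([0,T];L^2)$ solve \eqref{lin}. Put $M_0=\|v\|_{L^\infty L^2}$ and $M_{-1}=\|v\|_{L^\infty H^{-1}}$. Then for all $t\in[0,T]$ and $\varepsilon\in(0,1]$,
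\begin{equation}\label{key}
\|v(t)\|\le e^{-\kappa t}\|v(0)\|+Cb^K\Big(\varepsilon M_0+\varepsilon^{-K}\big(M_{-1}+\|F\|_{L^1L^2}\big)\Big).
\end{equation}
\end{proposition}

It is proved in Section~\ref{sec:AC}.

\subsection{Preliminaries: well-posedness and global stability}

We shall use the interpolation inequality
\begin{equation}\label{interp}
\|f\|_{L^\infty}\le C\|f\|^\theta\|f\|_{C^\alpha}^{1-\theta}.
\end{equation}

\begin{lemma}\label{lem:wp}
\textup{(a)} For $u_0\in H^1$ and $z\in Z$ there is a unique local solution. It extends as long as its $H^1$ norm stays bounded, and
\[
\|u\|_\cS\le C(1+\|u\|_{L^\infty H^1}+\|z\|_Z)^K.
\]
Two solutions with the same $z$ satisfy
\begin{equation}\label{lipschitz}
\|u(t)-u'(t)\|\le\exp\Big(C\int_0^t\big(\|u\|_{L^\infty}^{p-1}+\|u'\|_{L^\infty}^{p-1}\big)ds\Big)\|u_0-u'_0\|.
\end{equation}

\textup{(b)} Let $u$ be a solution on $[0,T]$ with $\|u\|_\cS+\|z\|_Z\le R$, and let $\|u'_0\|_{H^1}\le R$. Suppose that $\delta=\|u_0-u'_0\|+\|z-z'\|_Z$ is small enough in terms of $R$. Then the solution $u'$ with data $(u'_0,z')$ exists on $[0,T]$, satisfies $\|u'\|_\cS\le C_R$, and
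\begin{gather*}
\|u-u'\|_{L^\infty L^2}\le C_R\delta,\qquad\|u-u'\|_{L^{p-1}L^\infty}\le C_R\delta^\theta,\\
\|u-u'\|_{L^\infty H^1}\le C_R(\|u_0-u'_0\|_{H^1}+\delta^\theta).
\end{gather*}
\end{lemma}

\begin{proof}
Put $\mathfrak m=\|u\|_{L^\infty}+\|u'\|_{L^\infty}$. At each time,
\begin{gather*}
\|\cN(u)\|_{H^1}\le C\|u\|_{L^\infty}^{p-1}\|u\|_{H^1},\qquad\|\cN(u)-\cN(u')\|\le C\mathfrak m^{p-1}\|u-u'\|,\\
\|\cN(u)-\cN(u')\|_{H^1}\le C\mathfrak m^{p-1}\|u-u'\|_{H^1}+C\mathfrak m^{p-2}\|u-u'\|_{L^\infty}\|u'\|_{H^1}.
\end{gather*}

(a) Let $R=1+\|u_0\|_{H^1}+\|z\|_Z$. We use \eqref{strichartz}, Minkowski's inequality and $r>p-1$. On a time interval of length $cR^{-K}$, the right side of \eqref{duhamel} maps the $\cS$-ball of radius $CR$ to itself. It is a contraction there for the $L^\infty L^2$ distance, in which this ball is complete. Iterating gives existence and the polynomial bound. Gronwall's inequality gives \eqref{lipschitz}, and hence uniqueness.

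(b) Consider an interval $[0,t]$ on which $\|u-u'\|_{L^{p-1}L^\infty}\le1$. There, Gronwall's inequality bounds $u'$ in $H^1$, and (a) then bounds it in $\cS$. Gronwall's inequality in $L^2$ gives the bound $C_R\delta$, and \eqref{interp} gives the bound $C_R\delta^\theta$. For small $\delta$ the latter is less than $1/2$, so a continuity argument extends these bounds to $[0,T]$. The last estimate follows from Gronwall's inequality in $H^1$.
\end{proof}

We now introduce the Morawetz functional
\[
G(u)=\im\int\bar u\,X\cdot\nabla u.
\]
Integration by parts gives the classical identities
\begin{align*}
G'(u)[i\Delta u]&=2\sum_{j,k}\int\partial_kX_j\re(\partial_j\bar u\,\partial_ku)-\frac12\int\Delta(\dv X)|u|^2,\\
G'(u)[-i\cN(u)]&=\frac{p-1}{p+1}\int\dv X\,|u|^{p+1},\qquad G'(u)[-au]=-2\int aX\cdot\im(\bar u\nabla u).
\end{align*}
By $(\mathbf{S1})$ we have $|DX-\Id|+|\Delta\dv X|\le Ca$. In particular,
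\begin{equation}\label{morawetz}
G'(u)[i\Delta u]\ge2\|\nabla u\|^2-C\int a(|\nabla u|^2+|u|^2).
\end{equation}
For solutions, the chain rule and It\^o's formula used below are justified by applying them to $\Pi_{\le N}u$ and letting $N\to\infty$. This is legitimate because $\cN(u)\in L^1H^1$.

\begin{proposition}\label{prop:lyap}
There are $\varepsilon,C_*,c>0$ such that $\cE=E+C_*\|\cdot\|^2-\varepsilon G$ is comparable to $E$ and
\[
\cE'(u)[i\Delta u-au-i\cN(u)]\le-c\,\cE(u).
\]
\end{proposition}

\begin{proof}
Put $\mathcal D=\int a(|u|^2+|\nabla u|^2+|u|^{p+1})$. Along the unforced equation,
\[
\dot E=-\mathcal D-\re\int\bar u\,\nabla a\cdot\nabla u,\qquad\frac d{dt}\|u\|^2=-2\int a|u|^2,
\]
and
\[
\dot G\ge2\|\nabla u\|^2+c\int|u|^{p+1}-C\mathcal D.
\]
Fix $\varepsilon$ so small that $C\varepsilon\le1/2$ and $\varepsilon|G|\le E/2$. Since $a$ is smooth and nonnegative, $|\nabla a|^2\le Ca$. Hence
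\[
\Big|\int\bar u\,\nabla a\cdot\nabla u\Big|\le\varepsilon\|\nabla u\|^2+C\varepsilon^{-1}\int a|u|^2.
\]
For large $C_*$ we obtain
\[
\dot\cE\le-c\Big(\|\nabla u\|^2+\int|u|^{p+1}+\int a|u|^2\Big).
\]
Assumption $(\mathbf{S1})$ excludes $a\equiv0$. So Poincar\'e's inequality $\|u\|^2\le C(\|\nabla u\|^2+\int a|u|^2)$ holds, and it completes the proof.
\end{proof}

From now on,
\[
\rho(u)=(1+\cE(u))^{1/(p+1)}.
\]
The sublevel sets of $\rho$ are compact in $L^2$. Indeed, they are bounded in $H^1$, and $\cE$ is lower semicontinuous for weak $H^1$ convergence.

\begin{corollary}\label{cor:lyap}
If $z=0$, then $E(u(t))\le Ce^{-ct}E(u_0)$. For the noises in $(\mathbf{S3})$ the solution is almost surely global, and there is $c>0$ such that
\[
\xi(u_0,z):=1+\sup_{t\le T}\big(\rho(u(t))-e^{-ct}\rho(u_0)\big)_++\|z\|_{C^{1/3}}
\]
has Gaussian tails, uniformly in $u_0$. For Haar noise, $\xi$ is bounded uniformly in $u_0$ and in $z\in\supp\mathscr D(z)$. The size of the solution satisfies $b\le C(\rho(u_0)+\xi)^K$.
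\end{corollary}

\begin{proof}
The first assertion is immediate from Proposition~\ref{prop:lyap}. For $g\in\cH$,
\[
|\cE'(u)g|\le C_g\rho^p,\qquad|\cE''(u)(g,g)|\le C_g\rho^{p-1}.
\]
For Haar noise, the paths in the support are uniformly Lipschitz, and so $\dot\rho\le-c\rho+C$.

For white noise, It\^o's formula and the concavity of $x\mapsto x^{1/(p+1)}$ give, up to the maximal time of existence,
\[
d\rho\le(-c\rho+C)\,dt+dM,
\]
where $M$ is a continuous local martingale with $d\langle M\rangle\le C\,dt$. Thus
\[
\rho(u(t))\le e^{-ct}\rho(u_0)+C+2\sup_{s\le t}|M_s|.
\]
The last term has Gaussian tails, and so does $\|z\|_{C^{1/3}}$. Lemma~\ref{lem:wp}(a) now gives global existence and the bound on $b$.
\end{proof}

\subsection{Asymptotic compactness via the Morawetz multiplier}\label{sec:AC}

\subsubsection{The linearized equation}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Write $f=v_t-i\Delta v$ and $W=\frac{p-1}2|u|^{p-3}u^2$. Then
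\[
\|f\|_{L^1L^2}\le Cb^{p-1}M_0+\|F\|_{L^1L^2}.
\]
The real potential $\frac{p+1}2|u|^{p-1}$ does not contribute to the mass balance:
\begin{equation}\label{mass}
\frac d{dt}\|v\|^2=-2\int a|v|^2+2\im\int W\bar v^2+2\langle F,v\rangle.
\end{equation}

\emph{Step 1: the damping.} Put $\Lambda=(1-\Delta)^{1/2}$ and $w=\Lambda^{-1}v$. Then $w_t=i\Delta w+\Lambda^{-1}f$, $\|w\|=\|v\|_{H^{-1}}$ and $\|\nabla w\|^2=\|v\|^2-\|w\|^2$. An integration by parts gives
\[
|G(w)|\le C\|w\|\|v\|,\qquad|G'(w)\Lambda^{-1}f|\le C\|w\|\|f\|.
\]
The multipliers $\partial_j\Lambda^{-1}$ have order $0$, so their commutators with $a$ have order $-1$. Hence
\[
\int a|\nabla w|^2\le\int a|v|^2+C\|w\|\|v\|.
\]
By \eqref{morawetz},
\[
\frac d{dt}G(w)\ge2\|v\|^2-C_a\int a|v|^2-C\|w\|(\|v\|+\|f\|),
\]
where $C_a\ge1$ depends only on $a$ and $X$. The potentials enter only through $f$, and $f$ is multiplied by the weak norm $\|w\|$.

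Take $\kappa=1/C_a$ and $Y=\|v\|^2-\kappa G(w)$. With \eqref{mass} we obtain
\[
\dot Y\le-2\kappa Y+2\im\int W\bar v^2+2\|F\|\|v\|+C\|w\|(\|v\|+\|f\|).
\]
Integrating in time,
\begin{equation}\label{step1}
\begin{aligned}
\|v(t)\|^2\le{}&e^{-2\kappa t}\|v(0)\|^2+2\Big|\int_0^t\!\!\int e^{-2\kappa(t-s)}\overline Wv^2\,dx\,ds\Big|\\
&+2M_0\|F\|_{L^1L^2}+CM_{-1}(M_0+\|f\|_{L^1L^2}).
\end{aligned}
\end{equation}

\emph{Step 2: the oscillation of $v^2$.} Let $\Theta(s,x)$ be smooth, and put $y=\Lambda^{-2}v$, so that $\Delta y=y-v$. Then
\begin{align*}
\frac d{ds}\int\Theta vy&=\int\Theta_svy+i\int v\big(\Delta(\Theta y)+\Theta\Delta y\big)+\int\Theta(fy+v\Lambda^{-2}f)\\
&=-2i\int\Theta v^2+O\big(\|\Theta\|_{C^2}\|v\|_{H^{-1}}(\|v\|+\|f\|)\big),
\end{align*}
where $C^2$ refers to both space and time. Therefore
\begin{equation}\label{step2}
\Big|\int_0^t\!\!\int\Theta v^2\Big|\le C\|\Theta\|_{C^2}M_{-1}(M_0+\|f\|_{L^1L^2}).
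\end{equation}

\emph{Step 3: smoothing the coefficient.} By \eqref{duhamel} and $H^1\subset L^{2p}$, we have $\|u(t)-u(s)\|\le Cb^p|t-s|^{1/3}$. With \eqref{interp}, this gives
\[
\|W(t)-W(s)\|_{L^\infty}\le Cb^p|t-s|^{\theta}\big(1+\|u(t)\|_{C^\alpha}+\|u(s)\|_{C^\alpha}\big)^{p-1}.
\]
Also $\|W\|_{L^1C^\alpha}\le Cb^{p-1}$. Extend $W$ in time by even reflection, and mollify it in space and time at scale $\delta\le1$. The result $W_\delta$ satisfies
\[
\|W-W_\delta\|_{L^1L^\infty}\le Cb^K\delta^\theta,\qquad\|W_\delta\|_{C^2}\le Cb^K\delta^{-3}.
\]
Apply \eqref{step2} with $\Theta=e^{-2\kappa(t-s)}\overline{W_\delta}$ and insert the result in \eqref{step1}:
\[
\|v(t)\|^2\le e^{-2\kappa t}\|v(0)\|^2+Cb^K\Big(\delta^\theta M_0^2+\delta^{-3}M_{-1}(M_0+\|F\|_{L^1L^2})+M_0\|F\|_{L^1L^2}\Big).
\]
Choose $\delta^\theta=\varepsilon^2$, apply Young's inequality to the mixed terms, and take square roots.
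\end{proof}

\subsubsection{Asymptotic smoothing}
Each dyadic piece of $u$ almost solves the linearized equation. This gives a gain of regularity up to a decaying term.

\begin{proposition}\label{prop:smooth}
There is $\theta_0>0$ such that, for every $s\ge1$, every solution of size $b$, every $N$ and every $t\in[0,T]$,
\[
\|\Pi_Nu(t)\|\le e^{-\kappa t}\|\Pi_Nu_0\|+C_sb^KN^{-s-\theta_0}\Big(1+\sup_{[0,T]}|u|_s\Big).
\]
\end{proposition}

\begin{proof}
We first prove a paralinearization estimate of the usual kind:
\begin{equation}\label{para}
\|\Pi_N\cN(u)-D\cN(u)\Pi_Nu\|\le C_sN^{-s-\alpha}\|u\|_{C^\alpha}^{p-1}|u|_s.
\end{equation}
Write $u=u^-+u^+$, where $u^-=\Pi_{\le L}u$ and $N/(16p)<L\le N/(8p)$. If $N<8p$, take $u^-=0$. Then $\Pi_Nu^-=\Pi_N\cN(u^-)=0$, and
\[
\|u^+\|_{L^\infty}\le CN^{-\alpha}\|u\|_{C^\alpha},\qquad\|u^+\|\le C_sN^{-s}|u|_s.
\]
The function on the left side of \eqref{para} equals
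\[
\Pi_N\big(\cN(u)-\cN(u^-)-D\cN(u^-)u^+\big)+[\Pi_N,D\cN(u^-)]u^++\big(D\cN(u^-)-D\cN(u)\big)\Pi_Nu^+.
\]
The first and third terms are at most $C\|u\|_{L^\infty}^{p-2}\|u^+\|_{L^\infty}\|u^+\|$ in $L^2$. For the second, $\Pi_N$ commutes with complex conjugation, and its kernel gives $\|[\Pi_N,c]\|_{L^2\to L^2}\le CN^{-\alpha}\|c\|_{C^\alpha}$ for any function $c$. This proves \eqref{para}. The same splitting and the smoothness of $a$ give $\|[\Pi_N,a]u\|\le C_sN^{-s-\alpha}|u|_s$.

Now $v=\Pi_N(u-z)$ solves \eqref{lin} with
\[
F=-[\Pi_N,a]u-i\big(\Pi_N\cN(u)-D\cN(u)\Pi_Nu\big)+\big(i\Delta-a-iD\cN(u)\big)\Pi_Nz.
\]
Put $Q=1+\sup_{[0,T]}|u|_s$. Since $\cH$ is a finite-dimensional space of smooth functions,
\[
\|F\|_{L^1L^2}\le C_sb^pN^{-s-\alpha}Q,\qquad M_0\le C_sbN^{-s}Q,\qquad M_{-1}\le CN^{-1}M_0.
\]
Apply \eqref{key} with $\varepsilon=N^{-\theta_0}$, where $\theta_0=\alpha/(K+1)$ and $K$ is the exponent in \eqref{key}.
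\end{proof}

\section{Geometric control approach}\label{sec:control}

From now on $T=200$; this value is used only in Lemma~\ref{lem:ucp}. Let $\ell$ be the law of $z$ in $Z$.

For Haar noise, let $(\psi_k)$ list the primitives of the functions $g_j\mathbf 1_{[l,l+1)}$ and $g_jh_{nl}$, $n\ge1$, that are supported in $[0,T]$. For white noise we add the level $n=0$ and use the L\'evy--Ciesielski expansion of Brownian motion. In both cases $(\mathbf{H5})$ holds, and $0\in\supp\ell$.

Given a solution $u$ and $h\in Z_0$, let $Ah=v(T)$, where $v$ solves \eqref{lin} with $v(0)=0$ and $F=\dot h$.

\begin{proposition}\label{prop:dense}
Let $u_0\in H^1$. For Haar noise, assume in addition that $u\in C([0,T];H^2)$ almost surely. Then $A(Z_0)$ is almost surely dense in $L^2$.
\end{proposition}

The proof uses the adjoint equation
\begin{equation}\label{adj}
\varphi_t=i\Delta\varphi+a\varphi+(iD\cN(u))^*\varphi,\qquad\varphi\in C([0,T];L^2),
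\end{equation}
where the star denotes the pointwise adjoint of a real-linear map of $\mathbb C$.

\subsection{Observability of the noise}

Let $\mathcal Q$ be the set of polynomials $Q(u)$ in $u,\bar u$, of degree at most $p-1$, whose coefficients are smooth functions of $x$. For $Q\in\mathcal Q$, the function $t\mapsto Q(u(t))$ is continuous with values in $L^2$.

\begin{lemma}\label{lem:obs}
Under the assumptions of Proposition~\ref{prop:dense}, the following holds almost surely. If $\varphi$ solves \eqref{adj}, $Q\in\mathcal Q$ and $\langle\varphi(t),Q(u(t))\rangle\equiv0$, then
\[
\langle\varphi(t),DQ(u(t))h\rangle\equiv0\qquad\text{for all }h\in\cH.
\]
\end{lemma}

\begin{proof}
\emph{Haar noise.} Here $\varphi_t$ is continuous in $H^{-2}$, the function $Q(u)$ is continuous in $H^2$, and $u_t-\dot z$ is continuous in $L^2$. Therefore
\[
\frac d{dt}\langle\varphi,Q(u)\rangle=c(t)+\sum_j\alpha_j(t)\eta_j(t),\qquad\alpha_j=\langle\varphi,DQ(u)g_j\rangle,
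\]
with $c$ continuous. The same formula for the polynomial $DQ(u)g_j$ shows that $\alpha_j$ is Lipschitz. The left side vanishes, so $\alpha_j\equiv0$ by Lemma~\ref{lem:haar}.

\emph{White noise.} Fix $t<T$ and consider the rescaled paths
\[
z^{t,\tau}(\sigma)=\tau^{-1/2}\big(z(t+\tau\sigma)-z(t)\big),\qquad\sigma\in[0,1].
\]
They all have the same law, which has full support among continuous $\cH$-valued paths starting at $0$. By Fatou's lemma and Blumenthal's zero--one law, they almost surely visit any given nonempty open set of such paths for arbitrarily small $\tau$. By Fubini's theorem, almost surely the following holds for a.e.\ $t$: for every $h\in\cH$ there are $\tau_k\downarrow0$ such that $z^{t,\tau_k}(\sigma)\to\sigma h$ uniformly in $\sigma$.

Fix such a $t$ for which, in addition, $u(t)\in L^\infty$ and $t$ is a Lebesgue point of $\|u(\cdot)\|_{L^\infty}^{p-2}$. Write $\delta_s=z(t+s)-z(t)$. We have $\cN(u)\in L^\infty L^2$ and $|u|^{p-1}\varphi\in L^\infty L^{6/5}\subset L^\infty H^{-1}$. Duhamel's formula therefore gives
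\[
\|u(t+s)-u(t)-\delta_s\|\le Cs^{1/2},\qquad\|\varphi(t+s)-\varphi(t)\|_{H^{-1}}\le Cs^{1/2}.
\]
By assumption,
\begin{align*}
0={}&\big\langle\varphi(t+s),Q(u(t)+\delta_s)-Q(u(t))\big\rangle\\
&+\big\langle\varphi(t+s),Q(u(t+s))-Q(u(t)+\delta_s)\big\rangle+\big\langle\varphi(t+s)-\varphi(t),Q(u(t))\big\rangle.
\end{align*}
The first term is $\langle\varphi(t),DQ(u(t))\delta_s\rangle+o(\|\delta_s\|)$. Since $Q(u(t))\in H^1$, the other two are bounded by $C_ts^{1/2}(1+\|u(t+s)\|_{L^\infty}^{p-2})$.

Average over $s\in(0,\tau_k)$, divide by $\tau_k^{1/2}$, and let $k\to\infty$. We get
\[
|\langle\varphi(t),DQ(u(t))h\rangle|\le C'_t,
\]
where $C'_t$ does not depend on $h$. A bounded linear function of $h\in\cH$ is zero. This holds for a.e.\ $t$, hence for all $t$ by continuity.
\end{proof}

\subsection{Unique continuation from a slab}

The next proof borrows from Kenig, Ponce and Vega \cite{KPV} the device of integrating forward or backward in time according to the sign of a frequency.

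\begin{lemma}\label{lem:ucp}
Let $\varphi\in C([0,200];L^2(\T^d))$ satisfy $\varphi_t=i\Delta\varphi+f$, where $|f(t,x)|\le V(t)|\varphi(t,x)|$ and $V\in L^1(0,200)$. Suppose that $\varphi$ vanishes for all times in a slab $\{x_1\in I\}$, with $I$ open and nonempty. Then $\varphi(100)=0$.
\end{lemma}

\begin{proof}
We may assume that $0\in I$. Restrict $\varphi$ and $f$ to $0<x_1<2\pi$ and extend them by zero to $\R\times\T^{d-1}$. The equation remains valid.

For $\lambda>0$ put $w=e^{\lambda x_1}\varphi$ and $M(t)=\|w(t)\|$. Let $\hat w(t,\omega,k)$ be the unitary Fourier transform of $w$, with $\omega\in\R$ and $k\in\mathbb Z^{d-1}$. Then
\[
\partial_t\hat w=\big(2\lambda\omega+i(\lambda^2-\omega^2-|k|^2)\big)\hat w+\widehat{e^{\lambda x_1}f}.
\]
Since $w$ is supported in $0\le x_1\le2\pi$, the Cauchy--Schwarz inequality gives $\|\hat w(t,\omega,\cdot)\|_{\ell^2}\le M(t)$ for every $\omega$.

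Put $\tau=9/\lambda$ and let $\tau\le t\le200-\tau$. Integrate the equation forward from $t-\tau$ when $\omega<0$, and backward from $t+\tau$ when $\omega>0$. In both cases the propagator has modulus at most $1$. As $\int_0^\infty e^{-4\lambda\tau\omega}d\omega=1/36$, we obtain
\[
M(t)\le\tfrac16M(t-\tau)+\tfrac16M(t+\tau)+\int_{t-\tau}^{t+\tau}V(s)M(s)\,ds.
\]
For large $\lambda$, the integral of $V$ over any interval of length $2\tau$ is at most $1/6$. Then $M(t)\le\frac12\max_{|s-t|\le\tau}M(s)$. Starting from $t=100$, we can iterate this $\lfloor100/\tau\rfloor$ times:
\[
\|\varphi(100)\|\le M(100)\le2^{1-100\lambda/9}e^{2\pi\lambda}\max_t\|\varphi(t)\|.
\]
Since $\frac{100}9\log2>2\pi$, the right side tends to zero as $\lambda\to\infty$.
\end{proof}

\subsection{Approximate controllability}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $\varphi_T$ be orthogonal to $A(Z_0)$, and solve \eqref{adj} backward from $\varphi(T)=\varphi_T$. By duality,
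\[
\int_0^T\langle\varphi,\dot\psi_k\rangle\,dt=\langle\varphi_T,A\psi_k\rangle=0\qquad\text{for all }k.
\]
The function $\langle\varphi(t),g_j\rangle$ is orthogonal to all $h_{nl}$ with $n\ge1$, so it is constant on each interval $(l/2,(l+1)/2)$. It is continuous and has mean zero, so it vanishes. Thus $\varphi(t)\perp\cH$ for all $t$.

Suppose that $e$ is smooth and $\langle\varphi(t),e\rangle\equiv0$. Differentiating in time gives $\langle\varphi,Q(u)\rangle\equiv0$ for
\[
Q(u)=-i\Delta e+ae+iD\cN(u)e\in\mathcal Q.
\]
Apply Lemma~\ref{lem:obs} $p-1$ times with the same $h\in\cH$. Since $D\cN(u)e$ is homogeneous of degree $p-1$ in $u$, we get $\langle\varphi(t),iD\cN(h)e\rangle\equiv0$.

By induction, $\varphi(t)\perp\cH_n$ for all $n$ and $t$. By $(\mathbf{S2})$, $\varphi$ vanishes in a slab. Lemma~\ref{lem:ucp} gives $\varphi(100)=0$, and uniqueness for \eqref{adj} gives $\varphi_T=0$.
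\end{proof}

\begin{lemma}\label{lem:example}
The space \eqref{example} satisfies $(\mathbf{S2})$.
\end{lemma}

\begin{proof}
Put $\mathcal W=\bigcup_n\cH_n$. The space $\cH$ is complex, and
\[
D\cN(h)e+D\cN(ih)e=(p+1)|h|^{p-1}e.
\]
So the complex space $\mathcal W\cap i\mathcal W$ contains $\chi$ and is stable under multiplication by $|h|^{p-1}$ for every $h\in\cH$.

The real functions $|h|^{p-1}$ separate each point of $O=\{\chi\ne0\}$ from every other point of $\T^d$. Indeed, their values determine $|\chi|$, and on $O$ they also determine $|1+e^{ix_j}|$ and $|1+ie^{ix_j}|$, hence $x_j$. By the Stone--Weierstrass theorem, the closed unital algebra that they generate contains $C_c(O)$. So the closure of $\mathcal W$ contains $\chi C_c(O)=C_c(O)$. Finally, the open set $O$ contains a slab.
\end{proof}

\section{Mixing for NLS equations}\label{sec:apply}

Take $H=L^2$. Let $S(u_0,z)=u(T)$ if the solution exists on $[0,T]$, and $S(u_0,z)=0$ otherwise. By Lemma~\ref{lem:wp}(b), the set of existence is relatively open in $\{\rho\le R\}\times Z$, where $\{\rho\le R\}$ carries the $L^2$ topology, and $S$ is continuous there. In particular, $S$ is Borel.

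Put $u_n=u(nT)$. Let $b_n$ be the size of the solution on the block $[nT,(n+1)T]$, and let $Q_{s,n}$ be the supremum of $1+|u(t)|_s$ on that block. By Corollary~\ref{cor:lyap}, for every $k\ge1$,
\begin{equation}\label{moments}
\sup_n\E b_n^k\le C_k\rho(u_0)^{Kk}.
\end{equation}
For Haar noise, $b_n\le C\rho(u_0)^K$ for every sequence of paths in $\supp\ell$.

Iterating Proposition~\ref{prop:smooth} gives, for $t$ in the $n$-th block,
\begin{equation}\label{iter}
\|\Pi_Nu(t)\|\le e^{-\kappa t}\|\Pi_Nu_0\|+C_sN^{-s-\theta_0}\sum_{j\le n}e^{-\kappa T(n-j)}b_j^KQ_{s,j}.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $s=1+l\theta_0$ with $l\ge0$ an integer, and let $\|u_0\|_{H^1}+|u_0|_s\le R$. Then $\sup_n\E Q_{s,n}^k\le C(s,k,R)$ for every $k$. For Haar noise, $Q_{s,n}\le C(s,R)$ for every $n$ and every sequence of paths in $\supp\ell$.
\end{lemma}

\begin{proof}
We have $Q_{1,n}\le Cb_n$. By \eqref{iter},
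\[
Q_{s+\theta_0,n}\le1+|u_0|_{s+\theta_0}+C_s\sum_{j\le n}e^{-\kappa T(n-j)}b_j^KQ_{s,j}.
\]
The lemma follows by induction on $l$, using \eqref{moments} and H\"older's inequality.
\end{proof}

We can now choose the phase space. For white noise, let $\cX=H^1$. For Haar noise, fix $\bar s=1+\bar l\theta_0>2$ and a number $R$. Let $\cX$ be the $L^2$-closure of the set of all states $u_n$, $n\ge0$, reached from the ball $\{|u_0|_{\bar s}\le R\}$ with paths in $\supp\ell$.

By Lemma~\ref{lem:reg}, this set $\cX$ is bounded for $|\cdot|_{\bar s}$. By the continuity of $S$, it is invariant. Solutions issued from it are bounded for $|\cdot|_{\bar s}$ and continuous in $H^1$, so they are continuous in $H^2$.

\begin{proposition}\label{prop:verify}
For both kinds of noise, $(\mathbf{H1})$--$(\mathbf{H5})$ hold on $\cX$. For Haar noise, $\xi$ is bounded.
\end{proposition}

\begin{proof}
Hypothesis $(\mathbf{H5})$ was noted in Section~\ref{sec:control}, and $(\mathbf{H4})$ is Proposition~\ref{prop:dense}.

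\smallskip
\noindent\textbf{Verification of $(\mathbf{H1})$.} This is Corollary~\ref{cor:lyap} together with \eqref{lipschitz}. We set $\xi=1$ where it is infinite or undefined, and for $z\notin\supp\ell$.

\smallskip
\noindent\textbf{Verification of $(\mathbf{H2})$.} Let $u^*$ be the solution with data $(u_*,z_*)$. Almost surely it exists and has finite size $b$. Let $J$ be the map $v(0)\mapsto v(T)$ for \eqref{lin} around $u^*$ with $F=0$, and let $A$ be as in Section~\ref{sec:control}.

Let $u$ and $u'$ be solutions with nearby data, driven by $z$ and $z+h$. Their difference solves \eqref{lin} with $F=\dot h$, except that the potential is replaced by
\[
\int_0^1D\cN\big(u+\sigma(u'-u)\big)\,d\sigma.
\]
By Lemma~\ref{lem:wp}(b), this potential tends to $D\cN(u^*)$ in $L^1L^\infty$. Gronwall's inequality then gives \eqref{diff}.

Now let $v_n$ solve \eqref{lin} around $u^*$ with $F=0$, where the $v_n(0)$ are unit vectors tending weakly to zero. The $v_n$ are bounded in $L^2$ and equicontinuous in $H^{-2}$, and $v_n(t)$ tends weakly to zero for each $t$. By the Arzel\`a--Ascoli theorem, $\|v_n\|_{L^\infty H^{-1}}\to0$. Letting $n\to\infty$ and then $\varepsilon\to0$ in \eqref{key}, we get
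\[
\limsup\|Jv_n(0)\|\le e^{-\kappa T}=:q_0.
\]

\smallskip
\noindent\textbf{Verification of $(\mathbf{H3})$.} By Corollary~\ref{cor:lyap}, for large $n_0$ all unforced solutions issued from $\cX_R$ are as small as we wish in $H^1$ at time $n_0T$. Apply Lemma~\ref{lem:wp}(b) on $[0,n_0T]$ with $u'_0=u_0$. It shows that the same is true, uniformly on $\cX_R$, when the noise path is uniformly small. This event has positive probability because $0\in\supp\ell$. So $(\mathbf{H3})$ holds with $R_0=2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
\emph{Step 1: convergence in $L^2$.} We claim that there is $\mu\in\mathcal P(H^1)$, invariant for the chain $u_n$, such that
\begin{equation}\label{L2}
\|\mathscr D(u_n)-\mu\|^*_{L(L^2)}\le C\rho(u_0)^{C}e^{-\gamma n^\beta}\qquad\text{for all }u_0\in H^1.
\end{equation}
For white noise this follows from Theorem~\ref{thm:criterion} and Proposition~\ref{prop:verify}.

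For Haar noise, the same results give exponential convergence, uniformly on every set that is bounded for $|\cdot|_{\bar s}$. The limit $\mu$ does not depend on the set, since $0\in\cX$ for every $R$. We pass to rough data by exponential attraction, as in \cite{LWXZZ}.

Let $s=1+l\theta_0$ with $0\le l<\bar l$. Suppose that the convergence is exponential and uniform on sets bounded for $\|\cdot\|_{H^1}+|\cdot|_{s+\theta_0}$. Let $u_0$ range over a set bounded for $\|\cdot\|_{H^1}+|\cdot|_s$. By \eqref{iter} and Lemma~\ref{lem:reg},
\[
\|\Pi_Nu_n\|\le C\big(e^{-\kappa Tn}N^{-s}+N^{-s-\theta_0}\big).
\]
Take $L$ comparable to $e^{\kappa Tn/\theta_0}$. Then $\tilde u=\Pi_{\le L}u_n$ is bounded for $\|\cdot\|_{H^1}+|\cdot|_{s+\theta_0}$, uniformly in $n$, and $\|u_n-\tilde u\|\le C/L$. By \eqref{lipschitz}, the trajectories issued from $u_n$ and $\tilde u$ separate at most like $e^{Ck}$ in $k$ steps. Therefore
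\[
\|\mathscr D(u_{n+k})-\mu\|^*_{L(L^2)}\le Ce^{Ck}L^{-1}+Ce^{-\gamma k}.
\]
Taking $k$ to be a small fixed fraction of $n+k$ gives exponential convergence on our set.

After $\bar l$ such steps we have uniform exponential convergence on bounded subsets of $H^1$. Every trajectory enters a fixed bounded subset within $C(1+\log\rho(u_0))$ steps. This proves \eqref{L2} with $\beta=1$.

\emph{Step 2: smoothness of $\mu$.} Take $u_0=0$ in Lemma~\ref{lem:reg}. The function $|\cdot|_s$ is lower semicontinuous on $L^2$, so \eqref{L2} gives
\[
\int|u|_s^k\,\mu(du)<\infty\qquad\text{for all }s\text{ and }k.
\]
In particular $\mu(C^\infty)=1$, and $\int\|u-\Pi_{\le L}u\|_{H^1}\,\mu(du)\le CL^{-\theta_0}$.

\emph{Step 3: convergence in $H^1$.} Take $s=1$ in \eqref{iter}, multiply by $N$, and take the $\ell^2$ norm over $N>L$. With \eqref{moments} this gives
\[
\E\|u_n-\Pi_{\le L}u_n\|_{H^1}\le C\rho(u_0)^C\big(e^{-\kappa Tn}+L^{-\theta_0}\big).
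\]
If $f$ is $1$-Lipschitz on $H^1$, then $f\circ\Pi_{\le L}$ is $CL$-Lipschitz on $L^2$. By \eqref{L2} and Step 2,
\[
\|\mathscr D(u_n)-\mu\|^*_{L(H^1)}\le C\rho(u_0)^C\big(Le^{-\gamma n^\beta}+e^{-\kappa Tn}+L^{-\theta_0}\big).
\]
Choose $L$ comparable to $e^{\gamma n^\beta/2}$. We obtain \eqref{L2} with the distance of $H^1$, the same $\beta$, and a smaller $\gamma$.

\emph{Step 4: conclusion.} The convergence from every initial state shows that $\mu$ is the only invariant measure of the chain $u_n$ in $H^1$. For any admissible time $t$, the image of $\mu$ under the evolution up to time $t$ is also invariant for this chain, so it equals $\mu$. Thus $\mu$ is the unique invariant measure of the process $u(t)$.

For $t=t'+nT$ with $0\le t'<T$, apply Step 3 with initial state $u(t')$ and use Corollary~\ref{cor:lyap}. This gives \eqref{main} with $(1+E(u_0))^{C'}$ in place of $1+E(u_0)$, for some $C'\ge1$. The left side of \eqref{main} never exceeds $2$. We may therefore raise the bound to the power $1/C'$, at the cost of changing $C$ and $\gamma$.
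\end{proof}

\appendix
\section{Two lemmas on the noise}

\subsection{Transformation of the noise}
The following is a simple case of the measure transformation theorem of \cite{KNS}.

\begin{lemma}\label{lem:TV}
Assume $(\mathbf{H5})$ and let $F\subset Z_0$ be finite-dimensional. Let $\Phi\colon Z\to F$ satisfy $\sup\|\Phi\|_Z+\Lip\Phi\le\varepsilon$, where $\varepsilon$ is small enough in terms of $F$. Then $\Id+\Phi$ is a homeomorphism of $Z$, and
\[
\|(\Id+\Phi)_*\ell-\ell\|_{TV}\le C_F\,\varepsilon.
\]
\end{lemma}

\begin{proof}
The first assertion follows from the contraction principle. For the second, enlarge $F$ to the span of $\psi_1,\dots,\psi_k$ and condition on the $\zeta_j$ with $j>k$. We are left with a fixed density $\varrho\in W^{1,1}(\R^k)$ and a map $\phi\colon\R^k\to\R^k$ with $\sup|\phi|+\Lip\phi\le C\varepsilon$.

For $\sigma\in[0,1]$, the maps $\Id+\sigma\phi$ are bi-Lipschitz, with Jacobian $1+O(\varepsilon)$. By a change of variables, the total variation distance is at most
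\[
\int\big|\varrho(x+\phi(x))\det(\Id+D\phi(x))-\varrho(x)\big|\,dx\le C\varepsilon+C\varepsilon\int_0^1\!\!\int|\nabla\varrho(x+\sigma\phi(x))|\,dx\,d\sigma.
\]
The right side is at most $C\varepsilon(1+\|\nabla\varrho\|_{L^1})$.
\end{proof}

\subsection{Jumps of the Haar noise}
The next property is the Lipschitz observability of \cite{KNS}. We include a short proof.

\begin{lemma}\label{lem:haar}
For Haar noise, almost surely the following holds. If $\alpha\colon[0,T]\to\R^m$ is Lipschitz and $\sum_j\alpha_j\eta_j$ agrees a.e.\ with a continuous function, then $\alpha\equiv0$.
\end{lemma}

\begin{proof}
The process $\eta=(\eta_1,\dots,\eta_m)$ is a uniform limit of step functions, so it has one-sided limits everywhere. By assumption, $\alpha(t)$ is orthogonal to the jump of $\eta$ at $t$, for every $t\in(0,T)$.

Fix a dyadic point $t_0\in[0,T)$. For large $n$, consider the $m$ consecutive intervals of length $2^{-n}$ that start at $t_0$. Let $\Theta_n$ be the $m\times m$ matrix whose rows are the jumps of $\eta$ at their midpoints. The rows are bounded and $\alpha$ is Lipschitz, so
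\[
|\Theta_n\alpha(t_0)|\le C2^{-n}.
\]
Each entry of $\Theta_n$ is $-2c_n$ times its own coefficient of level $n$, plus terms of higher levels. Conditionally on the higher levels, the entries are therefore independent, with densities at most $C/c_n$. So the probability that some row lies within $2^{-n/2}$ of the span of the others is at most $C2^{-n/2}/c_n$, which is summable in $n$.

By the Borel--Cantelli lemma, almost surely $\|\Theta_n^{-1}\|\le C2^{n/2}$ for all large $n$. This event does not depend on $\alpha$. Hence $\alpha(t_0)=0$ at every dyadic point $t_0$, and $\alpha\equiv0$.
\end{proof}

\end{document}
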